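# The linearized quantum Boltzmann equation for lattice fermions at all kinetic times, via rough drivers

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider lattice fermions with a pair interaction of strength λ in dimension d ≥ 3, including the Hubbard model, in equilibrium at any positive temperature. We prove that, as λ → 0, the time correlations of the phase-space density are governed by the linearized Boltzmann–Nordheim equation up to time Tλ⁻², for every T. We also prove golden-rule damping of the two-point function on the same time scale. Previously only the second statement was known, for small T and d ≥ 4. The proof treats the Heisenberg evolution as a rough flow.

## 1. Introduction

### The model

Let $\Lambda=(\mathbb Z/L\mathbb Z)^d$, with dual lattice $\Lambda^*\subset\mathbb T^d=(\mathbb R/2\pi\mathbb Z)^d$. Measures on $\Lambda^*$ and $\mathbb T^d$ are normalized. Let $\omega,\hat V$ be real, even, analytic functions on $\mathbb T^d$. The fermions have $g\ge1$ spin states, and an index $j$ stands for a pair $(k_j,\sigma_j)$ of momentum and spin. Set

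$$H=\sum_1\omega(k_1)a_1^*a_1+\frac{\lambda}{4|\Lambda|}\sum_{1234}v_{1234}\,a_1^*a_2^*a_4a_3,$$

$$v_{1234}=\mathbf 1_{k_1+k_2=k_3+k_4}\big(\hat V_{13}\,\delta_{\sigma_1\sigma_3}\delta_{\sigma_2\sigma_4}-\hat V_{14}\,\delta_{\sigma_1\sigma_4}\delta_{\sigma_2\sigma_3}\big),\qquad \hat V_{ij}=\hat V(k_i-k_j).$$

The Hubbard model is the case $g=2$ with $\hat V$ constant.

Fix $\beta\in(0,\infty)$ and $\mu\in\mathbb R$. Let $\langle\cdot\rangle$ be the Gibbs state with density proportional to $e^{-\beta(H-\mu\sum a^*a)}$, and write $X(t)=e^{itH}Xe^{-itH}$. Put

$$W=(1+e^{\beta(\omega-\mu)})^{-1},\qquad \tilde W=1-W,\qquad W_\lambda(k)=\langle a_{k\sigma}^*a_{k\sigma}\rangle,$$

$$\omega_\lambda(k)=\omega(k)+\frac\lambda{|\Lambda|}\sum_{k'}\big(g\hat V(0)-\hat V(k-k')\big)W_\lambda(k').$$

The fluctuation of the phase-space density at wave vector $Q\in\Lambda^*$ is

$$\zeta_Q(f)=|\Lambda|^{-1/2}\sum_{k,\sigma}f(k)\big(a^*_{k+Q,\sigma}a_{k\sigma}-\langle a^*_{k+Q,\sigma}a_{k\sigma}\rangle\big).$$

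To describe the limit, let $k_4=k_1+k_2-k_3$ and

$$\Omega=\omega_1+\omega_2-\omega_3-\omega_4,\quad \mathcal M=\tfrac g2(\hat V_{13}^2+\hat V_{14}^2)-\hat V_{13}\hat V_{14},\quad \Theta=\tilde W_2W_3W_4+W_2\tilde W_3\tilde W_4 .$$

Define

$$\nu(k_1)=\int_0^\infty\! ds\int dk_2\,dk_3\;e^{is\Omega}\mathcal M\,\Theta,$$

$$\mathsf Lf(k_1)=\int_0^\infty\! ds\int dk_2\,dk_3\;2\cos(s\Omega)\,\mathcal M\,\Theta\,(f_1+f_2-f_3-f_4).$$

The proof shows that the first $s$-integral converges uniformly, and the second in operator norm on $L^2(\mathbb T^d)$. Since $\int_0^\infty2\cos(s\Omega)\,ds=2\pi\delta(\Omega)$, the operator $\mathsf L$ is the usual linearized Boltzmann–Nordheim (Uehling–Uhlenbeck) collision operator.

### The result

**Theorem.** *Let $d\ge3$ and $\omega(k)=-2\sum_j\cos k_j$. Let $\hat V,g,\beta,\mu$ be as above, and let $T<\infty$ be arbitrary. As $\lambda\to0$ with $\lambda^2L\to\infty$, the following hold uniformly in $\mathsf t\in[0,T]$.*

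**(a)** *The two-point function satisfies*

$$\max_{k\in\Lambda^*}\Big|e^{i\omega_\lambda(k)\mathsf t/\lambda^2}\big\langle a^*_{k\sigma}\,a_{k\sigma}(\mathsf t/\lambda^2)\big\rangle-W(k)e^{-\mathsf t\nu(k)}\Big|\to0 .$$

**(b)** *If $Q/\lambda^2\to q\in\mathbb R^d$ and $f,f'$ are continuous, then*

$$\big\langle\zeta_Q(f')^*\,\zeta_Q(f)(\mathsf t/\lambda^2)\big\rangle\to g\int_{\mathbb T^d}W\tilde W\,\overline{f'}\;e^{\mathsf t(iq\cdot\nabla\omega-\mathsf L)}f\,dk .$$

*The same conclusions hold for any $\omega$ satisfying condition (D) of Section 2.*

The limit includes the case where $L\to\infty$ is taken first.

Part (b) with $Q=0$ and $f=f'=\partial_1\omega$ is the kinetic limit of the Green–Kubo current correlation. This correlation is bounded and $T$ is arbitrary. By dominated convergence, its Laplace transform in kinetic time therefore converges on the whole half-plane $\operatorname{Re}z>0$.

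### Previous results

Lukkarinen and Spohn [LS1] proposed both problems. They described the density correlation in (b) as "considerably more difficult to handle". In [LS2] they proved the analogue of (a) for the lattice nonlinear Schrödinger equation, for $d\ge4$ and small $T$.

The best result for fermions is due to Madsen, Nam, Spohn and Tran [MNST]. They prove (a) for spinless fermions, $d\ge4$ and small $T$, under dispersive, interference and crossing hypotheses. They note that long kinetic times require new ingredients.

Other derivations of the quantum Boltzmann equation are conditional [ESY], term by term [BCEP], or in a different scaling [CC]. Long-time results are known for classical systems: hard spheres [BGSS, DHM] and the continuum nonlinear Schrödinger equation with Gaussian data [DH].

**What is new.** Part (a) removes the short-time restriction and reaches the physical dimension $d=3$. To my knowledge, part (b) was not known for any $T>0$ in any dimension.

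For general $\omega$, condition (D) replaces the hypotheses of [MNST], and I do not claim that it follows from them. The nonlinear equation far from equilibrium is not treated here.

### Method

We follow the scheme of Bailleul and Catellier [BC] for homogenization. They lift a rapidly oscillating vector field to a *rough driver*, made of its iterated integrals. They prove uniform Hölder bounds and identify the limit of the first two levels. A deterministic continuity estimate then gives convergence of the flow on any time interval.

Here the vector field is the commutator with the interaction. Polynomial degree plays the role of the number of derivatives, and dispersion replaces mixing. The collision operator appears as a second-level correction, as the effective drift does in [BC].

The continuity estimate adapts the remainder arguments of [Da, BG, DGHT]. Gubinelli and Sanjay [GS] used such arguments in a one-particle weak-coupling problem. We also use Kato smoothing as in [K, IO], Wick polynomials of a non-Gaussian state [LM, LP], and a cutoff of singular momenta inspired by [LS2].

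**Conventions.** Fix $T\ge1$ and a sequence $(\lambda,L,Q)$ as in the theorem, with $Q=0$ for part (a). The times $s,t,u$ are microscopic, and all time intervals lie in $[0,T\lambda^{-2}]$. Constants $C$ do not depend on $\lambda$, $L$, the interval, or the degree $n$. We write

$$C_n\ \text{ for a bound } Cn^C,\qquad E_n\ \text{ for a bound } (Cn)^{Cn}.$$

These may change from line to line. The symbol $o(1)$ refers to $\lambda\to0$ at fixed degree.

## 2. Dispersion

Let $p_t(x)=\int e^{ik\cdot x+it\omega_\lambda(k)}dk$. The only dispersive input is that, for some $\delta>0$,

$$\|p_t\|_{\ell^4}^2\le\phi(t):=C(1+|t|)^{-1-\delta}\qquad(|t|\le T\lambda^{-2}).\tag{D}$$

**Lemma 1.** *For nearest-neighbour hopping and $d\ge3$, condition (D) holds with $\delta=1/4$.*

*Proof.* We may take $t$ large and positive. Write $\omega_\lambda=\omega+\lambda\Sigma$. Each derivative of $\Sigma$ is bounded uniformly in $\lambda$ and $L$, and $\lambda t\le C\sqrt t$.

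Take a smooth product partition of unity $\chi_\iota$ on cubes of side comparable to $t^{-1/4}$. Let $p^\iota$ be the corresponding pieces of $p_t$, and let $p_0^\iota$ be the same pieces with $\Sigma=0$.

On a doubled cube, $\lambda t\Sigma(k)=\mathrm{const}+y\cdot k+r(k)$, with $y\in\mathbb Z^d$ and $|\partial^\alpha r|\le C_\alpha t^{|\alpha|/4}$. So a smooth cutoff of $e^{i\lambda t\Sigma}$ to that cube has Fourier coefficients bounded in $\ell^1$. Hence $\|p^\iota\|_4\le C\|p_0^\iota\|_4$.

Each $p_0^\iota$ is a product of one-dimensional factors with squared $\ell^2$ norm at most $Ct^{-1/4}$. By van der Corput's lemma, the squared supremum of a factor is at most $Ct^{-2/3}$. It is at most $Ct^{-3/4}/m$ if the support is at distance at least $mt^{-1/4}$ from the zeros of $\cos$, where $m\ge1$. Therefore

$$\sum_\iota\|p^\iota\|_4^4\le C\big(t^{-11/12}+t^{-1}\log t\big)^d .$$

Suppose some $x_j$ is at distance $\Delta\ge t^{11/20}$ from $-t\,\partial_j\omega(\operatorname{supp}\chi_\iota)$. Then the $k_j$-derivative of the phase has modulus at least $\Delta/2$, and its higher derivatives are $O(t)$. Each integration by parts gains a factor $C\sqrt t/\Delta$. So $p^\iota$ has $\ell^1$ norm $O(t^{-\infty})$ outside the box where all these distances are below $t^{11/20}$.

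A set $\{k:|\sin k-c|\le t^{-9/20}\}$ is covered by two intervals of length $Ct^{-9/40}$. So each $x$ lies in at most $Ct^{d/40}$ boxes. By Hölder's inequality,

$$\|p_t\|_4^4\le Ct^{3d/40-11d/12}\le Ct^{-5/2}.\qquad\square$$

By analyticity, $|p_t(x)|\le e^{C|t|-c|x|}$. Since $\lambda^2L\to\infty$, (D) also holds for the periodized propagator on $\Lambda$, which we now call $p_t$. As $\|p_t\|_2=1$, we also have

$$\|p_t\|_\infty^2\le\phi(t),\qquad\|p_t\|_3^3\le\phi(t).$$

## 3. The dynamics on Wick polynomials

For a translation-invariant kernel, let $|\cdot|_1$ be its $\ell^1$ norm with one position fixed. Let $\kappa_n$ be the truncated $n$-point function of the Gibbs state.

We use one external theorem, due to Salmhofer [S, Theorem 1]. For small $\lambda$, uniformly in $L$,

$$|\kappa_n|_1\le\lambda C^nn!\quad(n\ge4),\qquad\big|\kappa_2-\kappa_2|_{\lambda=0}\big|_1\le C\lambda.\tag{1}$$

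Its hypotheses are a small summable interaction, and determinant and decay bounds for the free imaginary-time covariance. They hold uniformly in $L$ because $\beta<\infty$ and $\omega,\hat V$ are analytic.

### Wick ordering

For $\xi=(x,\sigma,\pm)$, let $c_\xi$ be a Grassmann variable representing $a^*_{x\sigma}$ (sign $+$) or $a_{x\sigma}$ (sign $-$). Let $\bar\xi$ be $\xi$ with the sign reversed. In momentum space we write $\bar c_j,c_j$ for the symbols of $a_j^*,a_j$.

Let $\mathrm{Op}$ send a monomial to the antisymmetrized operator product. Then $\langle\mathrm{Op}F\rangle=(e^{\kappa(\partial)}F)(0)$, where $\kappa$ is the generating function of the truncated functions. Define

$${:}F{:}=\mathrm{Op}\big(e^{-\kappa(\partial)}F\big),\qquad\text{so that}\qquad\langle{:}F{:}\rangle=F(0).$$

Let $b_\xi$ be the position-space variables whose Fourier modes are $\bar c_j/\tilde W_j^{1/2}$ and $c_j/W_j^{1/2}$. The change of variables and its inverse have summable kernels. We identify the polynomial $(n!)^{-1/2}\sum F(\xi_1,\dots,\xi_n)b_{\xi_1}\cdots b_{\xi_n}$ with its antisymmetric kernel $F$. Kernels carry the $\ell^2$ inner product, and different degrees are orthogonal.

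For $F,F'$ of degree at most $n$,

$$\big|\langle{:}F'{:}^*\,{:}F{:}\rangle-(F',F)\big|\le\lambda E_n\|F'\|\,\|F\|.\tag{2}$$

To see this, use Grassmann sources $\eta,\eta'$. The anticommutation relations give

$$\langle{:}e^{\eta c}{:}\;{:}e^{\eta'c}{:}\rangle=\exp\Big(\kappa(\eta+\eta')-\kappa(\eta)-\kappa(\eta')-\tfrac12\textstyle\sum\eta_\xi\eta'_{\bar\xi}\Big).$$

So the expectation in (2) is a sum over partitions in which every block meets both factors. By Schur's test, each block is an operator on $\ell^2$ bounded by its $|\cdot|_1$ norm. The free pairings give $(F',F)$. There are at most $E_n$ other terms, and by (1) each is at most $\lambda E_n\|F'\|\|F\|$.

### The generator

An *$r\to m$ vertex* is an operator on polynomials with $m$ variables to the left of $r$ derivatives, whose kernel is translation invariant and conserves charge. Its *size* is the $|\cdot|_1$ norm of the kernel.

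**Lemma 2.** *We have $i[H,{:}F{:}]={:}\mathcal LF{:}$ with*

$$\mathcal L=\mathcal L_0+\lambda(A_++A_0+A_-)+\lambda^2D .$$

*Here $\mathcal L_0$ generates the free evolution with dispersion $\omega_\lambda$. The operators $A_+,A_0,A_-$ are vertices $1\to3$, $2\to2$, $3\to1$ of bounded size. They are the single, double and triple contractions with the quartic term given by Wick's theorem for the two-point function $W_\lambda$. The operator $D$ is a sum of vertices $r\to m$ with $r\ge3$, $m\in\{1,2\}$ and $r-m$ even, of size at most $E_r$.*

*Proof.* Write $H=\mathrm{Op}(\mathsf h)$. The anticommutation relations give

$$[H,\mathrm{Op}F]=\mathrm{Op}\Big(\big(\mathsf h(c_\xi+\tfrac12\partial_{\bar\xi})-\mathsf h(c_\xi-\tfrac12\partial_{\bar\xi})\big)F\Big),$$

with all derivatives placed on the right. Conjugation by $e^{\kappa(\partial)}$ replaces $c_\xi$ by $c_\xi+[\kappa(\partial),c_\xi]$.

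Move all derivatives to the right again. In each resulting term, every leg of $\mathsf h$ is kept, is replaced by a derivative, or is contracted with a truncated function. The uncontracted legs of the truncated functions are derivatives. At least one leg of $\mathsf h$ is a derivative.

By stationarity, $(\mathcal LF)(0)=\langle i[H,{:}F{:}]\rangle=0$ for all $F$. So the terms with no kept leg sum to zero.

Among the other terms, those containing no $\kappa_n$ with $n\ge4$ are the same as for the quasi-free state with two-point function $W_\lambda$. When $H$ is Wick ordered in that state, its quadratic part has dispersion $\omega_\lambda$. These terms give $\mathcal L_0$ and $A_+,A_0,A_-$.

A remaining term comes from the quartic part of $\mathsf h$ and contains some $\kappa_n$ with $n\ge4$. At most two legs of $\mathsf h$ are contracted, so the term has at least $1+(n-2)\ge3$ derivatives. By (1) it carries a second factor of $\lambda$ and has the stated size. ∎

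For $n\ge1$, let $\mathcal F_n$ be the space of homogeneous polynomials of degree $n$. For even $n$ we also require charge zero and the same total momentum as $\zeta_Q$. Every term of $\mathcal L$ preserves $\mathcal F=\bigoplus_{n\ge1}\mathcal F_n$.

We shall need the bound

$$\|A_0|_{\mathcal F_2}\|\le C\lambda^2.\tag{3}$$

The double contraction with $\bar c_{k+Q}c_k$ carries the factor $W_\lambda(k)-W_\lambda(k+Q)$. Since $|Q|\le C\lambda^2$, it suffices to show that $W_\lambda=(1+e^{\beta(\omega_\lambda-\mu)})^{-1}+O(\lambda^2)$.

Define a probability measure $\varrho$ by $\langle\{a_k(t),a_k^*\}\rangle=\int e^{-iEt}\varrho(dE)$. The KMS identity gives $W_\lambda(k)=\int(1+e^{\beta(E-\mu)})^{-1}\varrho(dE)$. By Lemma 2, $[a_k,H]-\omega_\lambda(k)a_k$ is $\lambda$ times a cubic Wick polynomial of bounded norm. By (2), the first two moments of $E-\omega_\lambda(k)$ under $\varrho$ are therefore $O(\lambda^2)$. Taylor's formula gives the claim.

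## 4. Contact operators

We call the arguments of a kernel *particles*. The unitary $U_t=e^{t\mathcal L_0}$ acts on each particle by convolution with $p_{\pm t}$. For a vertex $A$, set $A(t)=U_{-t}AU_t$.

A *contact operator of order $r$* acts on $r$ chosen particles of a kernel, not necessarily antisymmetric, by

$$(GF)(x)=F\big((x+y_1,\alpha_1),\dots,(x+y_r,\alpha_r)\big).$$

The shifts $y_i$ and the labels $\alpha_i=(\sigma_i,\pm)$ are fixed, and the other particles are untouched. Put $G(t)=GU_t$, where $U_t$ acts only on the chosen particles. Then $\|G(t)\|\le1$.

Let $\mathrm{Alt}$ be the antisymmetrizing projection. In degree $n$, an $r\to m$ vertex can be written as

$$A(t)=\frac{\sqrt{n!\,(n-r+m)!}}{(n-r)!}\ \mathrm{Alt}\sum_{G,G'}u_{G',G}\;G'(t)^*G(t),$$

where $G$ and $G'$ have orders $r$ and $m$, and $\sum|u_{G',G}|$ is the size. The prefactor is at most $C_n$ for $A_\pm$ and $A_0$, and at most $E_n$ for $D$. It therefore suffices to estimate the *elementary vertices* $G'(t)^*G(t)$, uniformly in the shifts and labels.

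### Smoothing estimates

The operator $G(t)G(u)^*$ is convolution with a product of $r$ factors $p_{\pm(t-u)}$. For $r\ge3$ its norm is at most $\phi(t-u)$.

For $r=2$ it is a Fourier multiplier $m_{t-u}(K)$ in the total momentum $K$ of the pair, with $|m_t|\le1$ and $\|m_t\|_{L^2}\le\phi(t)$. Hence $\|m_t\|_{L^{2+\delta}}\le\phi(t)^{2/(2+\delta)}$, which is integrable in $t$.

Fix $\theta<1$ with $\theta(2+\delta)>2$, and put $\gamma=(1-\theta)/4$. Define the bad set

$$\mathcal B=\Big\{K\in\Lambda^*:\ \int_{|t|\le T\lambda^{-2}}|m_t(K)|\,dt>\lambda^{-\theta}\ \text{ for some choice of the two signs}\Big\}.$$

By the inequalities of Minkowski and Chebyshev, $|\mathcal B|\le C\lambda^{2+2\epsilon}$ for some $\epsilon\in(0,\gamma]$.

For an interval $I$ of length $\tau$, the $TT^*$ argument and the bound $\|G(t)\|\le1$ give

$$\int_I\|G(t)F\|^2dt\le Ce_r^2\|F\|^2,\qquad e_1=\tau^{1/2},\quad e_2=\min(\tau,\lambda^{-\theta})^{1/2},\quad e_r=1\ \ (r\ge3).\tag{4}$$

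For $r=2$ this requires the momentum of the pair to be supported outside $\mathcal B$.

### The cutoff

Let $\Pi$ be the Fourier projection onto configurations in which no nonempty *proper* subset of *even* cardinality has total momentum in $\mathcal B$. It commutes with $U_t$ and $\mathrm{Alt}$, and it is the identity in degrees 1 and 2. In degree at least 3, (4) applies to every pair whenever $F=\Pi F$.

For an elementary term of $A_\pm$ or $A_0$ in degree $n$,

$$\|(1-\Pi)\,G'(t)^*G(t)\,\Pi\|\le C\,2^{n/2}\lambda^{1+\epsilon}.\tag{5}$$

To prove this, consider a nonempty proper even subset of the output particles.

* Suppose it contains all or none of the new particles. By momentum conservation, its momentum is that of a nonempty proper even subset of the input. So it is not bad.
* Suppose it contains some but not all of them. The Fourier kernel of $G'(t)^*$ has constant modulus on the set of new momenta with a given sum. So the momentum of the subset is uniformly distributed, and the bad part has squared norm at most $|\mathcal B|\,\|F\|^2$.

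Summing over subsets gives (5).

### A contact after a branching

**Lemma 3.** *Let $B(u)$ be an elementary $1\to3$ vertex. Let $G$ be a contact operator of order 3 that reads exactly $j$ of the three new particles, and let $t\ge u$.*

* *If $j=0$, then $G(t)B(u)=B(u)G(t)$.*
* *If $j=1$, then $G(t)B(u)=G_{\rm new}(u)^*Z(t,u)\,G_{\rm old}(t)$ with $\|Z(t,u)\|^2\le\phi(t-u)$. Here $G_{\rm new}$ and $G_{\rm old}$ have order 2. They act on the two unread new particles and on the two old particles that $G$ reads, respectively.*
* *If $j=2$ or $j=3$, then $\|G(t)B(u)\|\le\phi(t-u)$.*
* *If $j=2$ and $F=\Pi F$ has degree at least 3, then $\int_I\|G(u+s)B(u)F\|^2du\le C\phi(s)^2e_2^2\|F\|^2$.*

*Proof.* Let $x$ be the position of the branching at time $u$, and $x'$ the position of the contact at time $t$. Each new particle read by $G$ contributes a factor $p_{\pm(t-u)}(x'-x+y)$ with a fixed shift $y$, or zero if the labels differ.

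For $j=0$ the two operators act on different particles. For $j=1$, the operator $Z$ reads the parent particle at time $u$ and multiplies by the single propagator. For $j=3$ we convolve with a product of three propagators, whose $\ell^1$ norm is at most $\phi(t-u)$.

For $j=2$, let $P_s(z)$ be the product of the two propagators, with $s=t-u$ and $z=x'-x$. Then

$$\|G(u+s)B(u)F\|^2=\sum_z|P_s(z)|^2\,\|G_z(u)F_s\|^2 .$$

Here $F_s$ is $F$ with $U_s$ applied to the old particle that $G$ reads. The operator $G_z$ has order 2 and acts on that particle and the parent. Now use $\|P_s\|_\infty\le\|P_s\|_2\le\phi(s)$. The bound $\sum_z\|G_z(u)F_s\|^2\le\|F\|^2$ gives the third claim, and (4) gives the fourth. ∎

## 5. The rough driver

From now on $F\in\Pi\mathcal F$, and $\|\cdot\|_n$ is the operator norm on such $F$ of degree at most $n$. An interval $I=[s,t]$ has length $\tau$ and kinetic length $h=\lambda^2\tau\le1$. The definitions give

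$$\lambda e_1=h^{1/2},\qquad\lambda e_2^2=\min(h/\lambda,\lambda^{4\gamma})\le(\lambda h)^\gamma,\qquad\lambda e_2\le\min(h,\lambda)^{1/2}\le(\lambda h)^\gamma.\tag{6}$$

Let $\hat A_\bullet=\Pi A_\bullet\Pi$, except that we set $\hat A_0=0$ on $\mathcal F_2$. For a word $w=w_\ell\cdots w_1$ in the letters $+,0,-$, define

$$X_I^w=\lambda^\ell\int_{s<t_1<\dots<t_\ell<t}\hat A_{w_\ell}(t_\ell)\cdots\hat A_{w_1}(t_1)\,dt_1\cdots dt_\ell,\qquad X_I^\emptyset=1 .$$

We measure future triple contacts by the seminorm

$$[F]_s=\sup\Big(\int_s^{T\lambda^{-2}}\|G(u)F_n\|^2du\Big)^{1/2}.$$

The supremum is over the homogeneous components $F_n$ and all contact operators $G$ of order 3. The seminorm vanishes in degrees 1 and 2, and $[F]_s\le C\|F\|$ by (4).

By (4), duality and Cauchy–Schwarz,

$$\Big\|\lambda\int_IA_+(u)\Psi(u)\,du\Big\|^2\le C_n\lambda^2\int_I\|\Psi(u)\|^2du,\tag{7}$$

$$\lambda\int_I\big(\|A_-(u)F\|+\|A_+(u)^*F\|\big)\,du\le C_nh^{1/2}[F]_s .\tag{8}$$

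Neither inequality needs the cutoff $\Pi$. They give

$$\begin{aligned}\|X_I^wF\|&\le C_nh^{|w|/2}\|F\|&&\text{for }w\in\{+,\ ++\},\\ \|X_I^wF\|&\le C_nh^{|w|/2}[F]_s&&\text{for }w\in\{-,\ +-,\ --\}.\end{aligned}\tag{9}$$

For the word $--$, integrate over the later time first.

The word $-+$ produces the collision operator. Write

$$A_-(t)A_+(u)=\sum_{j=0}^3Y_j(t,u),$$

where in $Y_j$ exactly $j$ derivatives of $A_-$ fall on the variables created by $A_+$. Thus $Y_j$ is built from terms of type $j$ in Lemma 3, and it vanishes in degrees below $4-j$. The term $Y_3$ is the sum over all particles of a single one-particle Fourier multiplier, which conserves charge.

Set $Y=Y_2+Y_3$ in degree 2, and $Y=Y_3$ in every other degree. By Lemma 3, $\|Y(s,0)\|_n\le Cn\,\phi(s)$. Define

$$\Gamma=-\int_0^{1/\lambda}Y(s,0)\,ds,\qquad\Gamma_I=\lambda^2\int_IU_{-u}\Gamma U_u\,du .$$

These operators preserve the degree and commute with $\Pi$, and $\|\Gamma_I\|_n\le Cnh$. Outside degree 2 we have $\Gamma_I=h\Gamma$.

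Let $N=\lceil1/\gamma\rceil$.

**Lemma 4.**

*(i) If $|w|\le2N$ and $w$ has $\ell_0$ zeros, then*

$$\|X_I^w\|_n\le C_n|\log\lambda|^{|w|}\,h^{(|w|-\ell_0)/2}\,(\lambda h)^{\gamma\ell_0}.$$

*(ii) We have $\|X_I^{-+}\|_n\le C_nh^{1/2+\gamma}$. Moreover, uniformly in $I$,*

$$\|(X_I^{-+}+\Gamma_I)F\|\le C_n[F]_s+o(1)\|F\| .$$

*Proof.* (i) To a contact operator of order $r$ associate the map $\mathcal GF=(G(u)\,\Pi\,\mathrm{Alt}\,F)_{u\in I}$ into $L^2(I)$. Its norm is at most $Ce_r$ by (4), because order 2 occurs only in degrees at least 3. An elementary term of $X^w_I$ has the form

$$\lambda^\ell\,\mathcal G_\ell'^*\;\mathcal T(\mathcal G_\ell\mathcal G_{\ell-1}'^*)\cdots\mathcal T(\mathcal G_2\mathcal G_1'^*)\;\mathcal G_1,$$

where $\mathcal T$ restricts an integral kernel on $I\times I$ to the time-ordered triangle.

Split the triangle dyadically, as in the Rademacher–Menshov argument, until the triangles along the diagonal have side at most 1. There are $O(|\log\lambda|)$ generations of squares. The squares of one generation have disjoint rows and columns, so together they contribute at most $Ce_re_{r'}$, where $r,r'$ are the two orders involved. The kernel is bounded by 1, so the diagonal triangles contribute at most $\min(1,\tau)\le e_re_{r'}$.

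Up to logarithms, each letter $\pm$ thus costs $\lambda e_1e_3$, and each zero costs $\lambda e_2^2$. Now apply (6).

(ii) By (5) and (8), deleting the projection between the two vertices costs at most $C_n2^{n/2}\lambda^\epsilon h^{3/2}$. We then estimate the contribution of each $Y_j$.

For $Y_0$, commute the branching to the left. The elementary versions of (7) and (8) give the bound $C_nh[F]_s$.

For $Y_1$, pair with some $F'=\Pi F'$. At times $u<u'$, an elementary term is bounded by

$$\phi(u'-u)^{1/2}\,\|G_{\rm new}(u)F'\|\,\|G_{\rm old}(u')F\| .$$

Young's inequality, (4) and $\int_0^\tau\phi^{1/2}\le C\tau^{1/2}$ give the operator bound $C_n\lambda^2\tau^{1/2}e_2^2\le C_nh^{1/2}(\lambda h)^\gamma$.

For $Y_2$ in degree at least 3, the last claim of Lemma 3 and Cauchy–Schwarz give $C_n\lambda^2\tau^{1/2}e_2\le C_nh^{1/2}(\lambda h)^\gamma$.

What remains is

$$\lambda^2\int_IU_{-u}\Big(\int_0^{t-u}Y(s',0)\,ds'\Big)U_u\,du .$$

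Its norm is at most $C_nh$. It equals $-\Gamma_I+o(1)$ because $\phi$ is integrable.

This proves the second claim, and also the first when $2^{n/2}\lambda^\epsilon\le1$. Otherwise $|\log\lambda|\le Cn$, and the first claim follows from (i). ∎

Let $\mathcal W$ consist of the words of length at most 2 without a zero, and the words of length at most $N$ with a zero. The local expansion of the flow is

$$S_I=\sum_{w\in\mathcal W}X_I^w .$$

If $I_1$ and $I_2$ are the first and second halves of $I$, then

$$\|S_I-1\|_n\le C_nh^\gamma,\qquad\|S_{I_2}S_{I_1}-S_I\|_n\le C_nh^{1+\gamma}.\tag{10}$$

The first bound follows from (9) and Lemma 4. Whenever a zero is present, the factor $\lambda^\gamma$ absorbs the logarithms.

For the second bound, use Chen's relation $X_I^w=\sum_{w=w''w'}X^{w''}_{I_2}X^{w'}_{I_1}$. The products $X^{w''}_{I_2}X^{w'}_{I_1}$ that do not cancel are of three kinds:

* There is no zero, each factor has length at most 2, and the total length is at least 3. Then (9) and Lemma 4(ii) give $h^{1+\gamma}$.
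* There is a zero and the total length exceeds $N$. Then Lemma 4(i) gives $h^{(N+1)\gamma}\le h^{1+\gamma}$.
* There is a zero, and one factor has no zero and length at least 3. Then Lemma 4(i) gives $h^{3/2}$.

## 6. From the driver to the flow

Give the operator algebra the Hilbert norm $\langle X^*X\rangle^{1/2}$, which the dynamics preserves. Define

$$\Phi_tF=({:}U_tF{:})(-t).$$

By (2), $\Phi_t$ has norm at most $1+\lambda E_n$ on polynomials of degree at most $n$. At fixed degree it is asymptotically isometric, uniformly in $t$.

**Proposition 5.** *There is a polynomial bound $C_n$ such that, for fixed $h$ and $n$ with $C_nh^\gamma\le1$,*

$$\limsup_{\lambda\to0}\ \sup_{I=[s,t],\ \lambda^2|I|\le h}\ \|\Phi_s-\Phi_tS_I\|_n\le C_nh^{1+\gamma/2}.$$

*Proof.* By Lemma 2, on $\Pi\mathcal F$ we have

$$\Phi_s=\Phi_t+\lambda\int_I\Phi_u\,(\hat A_++\hat A_0+\hat A_-)(u)\,du+\Delta_I .$$

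The term $\Delta_I$ is additive in $I$. It collects the parts removed by $\Pi$, the action of $A_0$ on $\mathcal F_2$, and $D$. We bound these by (5), by (3), and by (4) with $r\ge3$, respectively. Writing $h_I=\lambda^2|I|$, we get

$$\|\Delta_I\|_n\le E_n\big(\lambda^\epsilon h_I+\lambda h_I+\min(h_I,\lambda h_I^{1/2})\big)\le E_n\lambda^\epsilon h_I^{1-\gamma/2}.$$

Define

$$R_I=\Phi_s-\Phi_tS_I-\Delta_I,\qquad\rho(h,n)=\sup_{0<h_I\le h}h_I^{-1-\gamma/2}\|R_I\|_n .$$

For fixed $\lambda$ and $L$, all spaces are finite dimensional and $R_I=O(|I|^2)$. So $\rho$ is finite, and bounded in $n$.

Splitting $I$ into halves gives the identity

$$R_I=R_{I_1}+R_{I_2}+(R_{I_2}+\Delta_{I_2})(S_{I_1}-1)+\Phi_t(S_{I_2}S_{I_1}-S_I).$$

The operator $S_{I_1}$ raises the degree by at most $2N$. The first two terms contribute at most $2^{-\gamma/2}\rho(h,n)$, which we absorb on the left. By (10),

$$\rho(h,n)\le C_nh^\gamma\,\rho(h/2,\,n+2N)+C_n+\lambda^\epsilon E_n .$$

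Iterating this inequality gives

$$\rho(h,n)\le\sum_{m\ge0}\big(C_{n+2Nm}+\lambda^\epsilon E_{n+2Nm}\big)\prod_{i<m}C_{n+2Ni}\,(2^{-i}h)^\gamma .$$

We have $C_{n+2Ni}\le C_n(1+2Ni)^C$. So if $C_nh^\gamma\le1$, the product is at most $(Cm)^{Cm}2^{-\gamma m(m-1)/2}$. This tends to zero, which justifies the iteration. It also decays fast enough to make the series with $E_{n+2Nm}$ converge.

Hence $\limsup_{\lambda\to0}\rho(h,n)\le C_n$. Since $\Delta_I\to0$, the proposition follows. ∎

## 7. Created particles do not recombine

Call a sequence $F=F_\lambda\in\Pi\mathcal F$ of bounded norm and degree *outgoing at $s=s_\lambda$* if $[F]_s\to0$. Set

$$\tilde S_I=1-\Gamma_I+X_I^++X_I^{++}.$$

This operator never lowers the degree.

**Lemma 6.** *Let $F$ be outgoing at $s$, and let $I=[s,t]$.*

*(i) $(S_I-\tilde S_I)F\to0$.*

*(ii) For every sequence $F'$ of bounded norm and degree, $(F,X_I^+F')\to0$ and $(F,X_I^{++}F')\to0$.*

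*(iii) $\Gamma_IF$ is outgoing at $s$, and $\tilde S_IF$ is outgoing at $t$.*

*Proof.* Part (i) follows from (9) and Lemma 4.

Both $X_I^+F'$ and $X_I^{++}F'$ have the form $\lambda\Pi\int_IA_+(u)\Psi(u)\,du$, with $\Psi(u)=F'$ or $\Psi(u)=X^+_{[s,u]}F'$. So (ii) follows from (8).

For $\Gamma_IF$, only degrees at least 3 matter. Truncating the integral that defines $\Gamma$ at a fixed time $s_0$ changes it by $O(s_0^{-\delta})$ in norm. The truncated operator is a combination of one-particle translations and spin matrix units. Its coefficients are bounded in $\ell^1$ uniformly in $\lambda$, because $\|p_{s'}\|_1$ is bounded for $|s'|\le s_0$. These one-particle operators commute with $U_u$, and they turn a contact operator into a contact operator or zero. So the truncated operator preserves the outgoing property. Now let $s_0\to\infty$.

It remains to show that, uniformly in $I$ and in paths $\Psi(u)\in\Pi\mathcal F_n$ with $\|\Psi(u)\|\le1$,

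$$\Big[\lambda\Pi\int_IA_+(u)\Psi(u)\,du\Big]_t\le C_n\sup_{u\in I}[\Psi(u)]_t+o(1).\tag{11}$$

Applied once, this gives $[X^+_{[s,u]}F]_u\to0$ uniformly in $u\in I$. Applied again, it gives $[X_I^{++}F]_t\to0$.

By (5) we may drop $\Pi$ in (11). Consider an elementary term $\Xi=\lambda\int_IB(u)\Psi(u)\,du$. Let $G$ be a contact operator of order 3 reading $j$ new particles, and let $t'\in[t,T\lambda^{-2}]$. We use Lemma 3 in each case.

*Case $j=0$.* By the dual form of (4),

$$\|G(t')\Xi\|^2\le C\lambda^2\int_I\|G(t')\Psi(u)\|^2du .$$

The integral over $t'$ is at most $C\sup_u[\Psi(u)]_t^2$.

*Cases $j=2,3$.* Here $\|G(t')\Xi\|\le\lambda\int_{t'-t}^\infty\phi\le C\lambda(1+t'-t)^{-\delta}$. The integral of the square over $t'$ is $o(1)$.

*Case $j=1$.* Restrict the total momentum of the two unread new particles to the complement of $\mathcal B$. As in the proof of (5), this changes $\Xi$ by at most $\lambda\tau|\mathcal B|^{1/2}=o(1)$. After this change, the dual form of (4) for $G_{\rm new}$ gives

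$$\|G(t')\Xi\|^2\le C\lambda^{2-\theta}\int_I\phi(t-u)\,\|G_{\rm old}(t')\Psi(u)\|^2du,$$

where we used $\phi(t'-u)\le\phi(t-u)$. This case needs $n\ge3$, so (4) applies to $G_{\rm old}$. The integral over $t'$ is at most $C\lambda^{2-2\theta}=o(1)$. ∎

## 8. All kinetic times

**Proposition 7.** *Let $F,F'$ be bounded sequences, both in $\mathcal F_1$ or both in $\mathcal F_2$. For every sequence $\mathsf t=\mathsf t_\lambda\in[0,T]$,*

$$\big\langle{:}F'{:}^*\;{:}F{:}(\mathsf t/\lambda^2)\big\rangle-\big(F',\,e^{\mathsf t(\lambda^{-2}\mathcal L_0-\Gamma)}F\big)\to0 .$$

*Proof.* Fix a large integer $J$, and put

$$h=T/J,\qquad\eta=h^{1+\gamma/4},\qquad n_0=\lfloor h^{-\epsilon'}\rfloor .$$

Choose $\epsilon'>0$ so small that, for large $J$, each polynomial bound $C_n$ used below is at most $h^{-\gamma/4}$ when $n\le n_0+4$. We let $\lambda\to0$ at fixed $J$, and then $J\to\infty$.

Divide $[0,\mathsf t/\lambda^2]$ into $J$ equal intervals $I_i=[t_i,t_{i+1}]$. Let $F^0=F$, and let $F^{i+1}$ be the part of $\tilde S_{I_i}F^i$ of degree at most $n_0$. The sequence $F^0$ is outgoing because its degree is at most 2. By Lemma 6, each $F^i$ is outgoing at $t_i$.

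Let $\Psi$ be any sequence of degree at most $n_0$ that is outgoing at $t_i$. Proposition 5 and Lemma 6(i) give

$$\|\Phi_{t_i}\Psi-\Phi_{t_{i+1}}\tilde S_{I_i}\Psi\|\le\eta\|\Psi\|+o(1).\tag{12}$$

*Step 1: moments of the degree.* Fix $i$ and write $I=I_i$. Let $F_n$ be the homogeneous components of $F^i$, and put

$$x_n=\|(1-\Gamma_I)F_n\|^2,\qquad y_n=\|X_I^+F_n\|^2 .$$

Apply (12) to $F_n$. Since $\Phi$ is asymptotically isometric and different degrees are orthogonal,

$$x_n+y_n\le(1+3\eta)\|F_n\|^2+o(1).$$

The bound $\|\Gamma_I\|_n\le Cnh$ gives $x_n\ge(1-Cnh)\|F_n\|^2$. Hence

$$y_n\le Cnh\|F_n\|^2+o(1).$$

So the branching rate is only *linear* in the degree, which is what allows arbitrary $T$.

The part of $\tilde S_IF^i$ of degree $n$ is

$$(1-\Gamma_I)F_n+X_I^+F_{n-2}+X_I^{++}F_{n-4}.$$

By Lemma 6(ii) and (iii), the first term is asymptotically orthogonal to the other two. By (9), the squared norm of the sum is therefore at most

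$$x_n+y_{n-2}+\eta\big(\|F_{n-2}\|^2+\|F_{n-4}\|^2\big)+o(1).$$

For an integer $\ell\ge1$, let $\mathsf m_\ell(F)=\sum_nn^\ell\|F_n\|^2$. Since $(n+2)^\ell-n^\ell\le C(\ell)n^{\ell-1}$, the preceding estimates give

$$\mathsf m_\ell(\tilde S_IF^i)\le(1+C(\ell)h)\,\mathsf m_\ell(F^i)+o(1).$$

Consequently $\limsup_{\lambda\to0}\mathsf m_\ell(\tilde S_{I_i}F^i)$ is bounded independently of $i$ and $J$.

*Step 2: summing the errors.* The part discarded at each step has norm at most $C(\ell)n_0^{-\ell/2}+o(1)$. For $\ell>4/\epsilon'$ and large $J$, this is at most $\eta+o(1)$. Summing (12) over $i$ and applying the dynamics for time $t_J$, we obtain

$$\limsup_{\lambda\to0}\big\|{:}F{:}(\mathsf t/\lambda^2)-{:}U_{t_J}F^J{:}\big\|\le CJ\eta\le Ch^{\gamma/4}.$$

Pair this with ${:}F'{:}$. By (2), only the component of $F^J$ with the same degree as $F$ contributes in the limit. Since $\tilde S$ never lowers the degree, that component is

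$$(1-\Gamma_{I_{J-1}})\cdots(1-\Gamma_{I_0})F .$$

This is the Euler scheme for an evolution whose generator $-U_{-u}\Gamma U_u$ is bounded in kinetic time. Hence

$$U_{t_J}(1-\Gamma_{I_{J-1}})\cdots(1-\Gamma_{I_0})=e^{\mathsf t(\lambda^{-2}\mathcal L_0-\Gamma)}+O(h)$$

on $\mathcal F_1\oplus\mathcal F_2$. Let $J\to\infty$. ∎

## 9. Identification of the limit

On $\mathcal F_1\oplus\mathcal F_2$ we have $Y(s,0)=U_{-s}A_-U_sA_+$, with norm at most $C\phi(s)$. Let $\Omega_\lambda$ and $\Theta_\lambda$ be formed from $\omega_\lambda$ and $W_\lambda$. Wick's theorem gives

$$A_+c_1=-\frac i{2|\Lambda|}\sum_{234}v_{1234}\,\bar c_2c_4c_3,\qquad A_-(\bar c_2c_4c_3)=-\frac i{|\Lambda|}\sum_1v_{1234}\,\Theta_\lambda\,c_1,\tag{13}$$

together with the adjoint formulas. The two terms of $\Theta_\lambda$ come from the two orders in the commutator. Note also that $\frac12\sum_{\sigma_2\sigma_3\sigma_4}v_{1234}^2=\mathcal M$ when momentum is conserved.

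**Proof of (a).** By (13) and conservation of spin,

$$-Y(s,0)c_1=|\Lambda|^{-2}\sum_{k_2,k_3}e^{is\Omega_\lambda}\mathcal M\,\Theta_\lambda\;c_1 .$$

For fixed $s$, this multiplier converges uniformly in $k_1$ to the integrand in the definition of $\nu$. It is dominated by $C\phi(s)$. So $\Gamma c_k=(\nu(k)+o(1))c_k$ uniformly in $k$.

We also have $\mathcal L_0c_k=-i\omega_\lambda(k)c_k$ and $\|c_k\|^2=W(k)$. Proposition 7, applied to arbitrary sequences $k_\lambda$ and $\mathsf t_\lambda$, gives (a).

**Proof of (b).** We have $\zeta_Q(f)={:}F_f{:}$, where

$$F_f=|\Lambda|^{-1/2}\sum_{k,\sigma}f(k)\,\bar c_{k+Q,\sigma}c_{k\sigma}.$$

By spin symmetry, $Y(s,0)$ preserves the space of such polynomials. The inner product satisfies $(F_{f'},F_f)\to g\int W\tilde W\,\overline{f'}f$. The operator $\lambda^{-2}\mathcal L_0$ multiplies $f$ by $i\lambda^{-2}(\omega_\lambda(k+Q)-\omega_\lambda(k))$, which converges uniformly to $iq\cdot\nabla\omega$.

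First take $Q=0$. Then

$$A_+\sum_1f_1\bar c_1c_1=-\frac i{4|\Lambda|}\sum_{1234}v_{1234}\,(f_1+f_2-f_3-f_4)\,\bar c_1\bar c_2c_4c_3,$$

and $U_s$ multiplies each term by $e^{is\Omega_\lambda}$. The operator $A_-$ contracts three of the four variables. The two choices that leave a $\bar c$ give equal contributions, computed from (13). The two choices that leave a $c$ give the same expression with $e^{-is\Omega_\lambda}$, after exchanging $(1,2)$ with $(3,4)$. So $-Y(s,0)$ sends $f$ to

$$|\Lambda|^{-2}\sum_{k_2,k_3}2\cos(s\Omega_\lambda)\,\mathcal M\,\Theta_\lambda\,(f_1+f_2-f_3-f_4).$$

This is a multiplication operator plus an integral operator.

For $Q\neq0$, (13) gives the same contractions, with some arguments of $\hat V$, $W_\lambda$ and $\omega_\lambda$ shifted by $Q$. Since $Q\to0$, the multiplier and the kernel converge to those of the integrand in the definition of $\mathsf L$, uniformly for bounded $s$. The bound $C\phi(s)$ on the $L^2$ operator norm passes to the limit. So the integral defining $\mathsf L$ converges in norm.

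Truncate the $s$-integrals in $\Gamma$ and $\mathsf L$ at $s_0$. The truncated limit operator has a continuous multiplier and kernel. For continuous $f,f'$, the matrix elements of the exponentials then converge term by term as Riemann sums, uniformly in $\mathsf t\le T$. The truncation changes both exponentials by $O(s_0^{-\delta})$ in norm. Letting $s_0\to\infty$ and applying Proposition 7 gives (b). ∎
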